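\documentclass[11pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\psl}{PSL}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ent}{\mathsf{H}}
\newcommand{\mi}{\mathsf{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\normalfont(\arabic*),topsep=1mm,itemsep=0mm}

\title{\bfseries Geodesic planes in a geometrically finite 3-manifold and entropy along planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
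The closed-or-dense theorems for geodesic planes in hyperbolic 3-manifolds of infinite volume rely on acylindricity, or on other structure that makes horocycles return at every scale. We prove a rigidity theorem that needs no such assumption. In any geometrically finite hyperbolic 3-manifold with Zariski dense fundamental group, either a geodesic plane is dense, or the limit points on its boundary circle agree with those of its own fundamental group, up to a set of Hausdorff dimension zero.

It follows that the closed-or-dense dichotomy holds within the class of circles that separate the limit set and meet it in positive dimension. In a generic quasifuchsian manifold, all these circles give dense planes.

The proof replaces unipotent recurrence by entropy. We show that an ergodic measure for the frame flow with positive entropy along geodesic planes either lives on one plane or has full dimension in the space of circles.
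\end{abstract}

\tableofcontents

\section{Introduction}
This paper treats two problems, one topological and one ergodic. The topological problem is to describe
\begin{enumerate}[label=(I)]
\item the geodesic planes that fail to be dense in a geometrically finite hyperbolic 3-manifold $M=\Gamma\backslash\HH^3$, with no assumption on the topology or the cusps of $M$.
\end{enumerate}
A plane $P$ in $M$ is given by a circle $C\subset S^2$, and its fundamental group by the stabilizer $\Gamma^C$. The limit set $\Lambda(\Gamma^C)$ lies in the intersection of $C$ with the limit set $\Lambda$ of $\Gamma$. Our main result says that this intersection contains almost nothing else, unless $P$ is dense.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a Zariski dense, geometrically finite Kleinian group, and let $C$ be a circle. Then at least one of the following holds:
\begin{enumerate}
\item The closure of $\Gamma C$ contains every circle that meets $\Lambda$. In particular, $P$ is dense in $M$.
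\item The set $(C\cap\Lambda)\setminus\Lambda(\Gamma^C)$ has Hausdorff dimension zero.
\end{enumerate}
\end{thm}

The theorem covers, for instance, all Zariski dense quasifuchsian and Schottky groups, and the Apollonian group. Its proof passes through the ergodic problem, which is to describe
\begin{enumerate}[label=(II)]
\item the invariant measures for the frame flow that have positive entropy along planes.
\end{enumerate}
Every frame is tangent to a geodesic plane. Roughly, a measure has \emph{positive entropy along planes} if knowing this plane still leaves exponentially many possibilities for the geodesic. The precise definition is in \S\ref{sec:entropy}.

\begin{thm}\label{thm:measure}
Let $\Gamma$ be any Kleinian group. Let $\mu$ be an ergodic invariant probability measure for the time-one map of the frame flow, with positive entropy along planes. Then either $\mu$ is carried by the frames tangent to a single plane, or the distribution of the tangent plane has entropy dimension $3$ in the $3$-dimensional space of circles.
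\end{thm}

\paragraph{Geodesic planes in hyperbolic 3-manifolds.}
We take Kleinian groups to be torsion-free. By Selberg's lemma, this costs nothing in Theorem~\ref{thm:main}. Let $\cC_\Lambda$ be the space of circles that meet $\Lambda$. A circle \emph{separates} $\Lambda$ if both of its complementary disks meet $\Lambda$. Equivalently, its plane enters the interior of the convex core.

In finite volume, Ratner \cite{Rat} and Shah \cite{Sha} proved that planes are closed or dense. McMullen, Mohammadi and Oh \cite{MMO1,MMO2} extended this to the interior of the core of a convex cocompact acylindrical manifold, and Benoist and Oh \cite{BO} to a class of acylindrical manifolds with cusps. Torkaman and Zhang \cite{TZ} classified the closures of planes lying outside the core. This leaves the planes that cross the core of a general geometrically finite manifold. There are partial results for circle packing limit sets \cite{Kha,Zh2}, but the problem is recorded as unresolved even for the Apollonian group \cite{Mil,Oh}.

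The closest precedent for Theorem~\ref{thm:main} is a density criterion in \cite{MMO2} for convex cocompact manifolds with incompressible boundary. It requires $C\cap\Lambda$ to contain a Cantor set of positive modulus. This is a condition at every point and every scale of the Cantor set, and it is strictly stronger than having positive dimension.

\paragraph{The closed-or-dense dichotomy.}
Let $\cC^+$ be the set of circles $C$ that separate $\Lambda$ and satisfy $\dim_H(C\cap\Lambda)>0$. By Marstrand's slicing theorem, such circles are plentiful when $\dim_H\Lambda>1$.

\begin{thm}\label{thm:dichotomy}
Let $\Gamma$ be Zariski dense and geometrically finite. Every $\Gamma$-invariant subset of $\cC^+$ is either dense in $\cC_\Lambda$, or closed and discrete in $\cC^+$. Only countably many circles in $\cC^+$ have a non-dense orbit, and each of them has nonelementary stabilizer.
\end{thm}

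For convex cocompact acylindrical manifolds, $\cC^+$ is the set of all separating circles \cite[Thm.~3.1]{MMO2}, so this contains the main theorem of that paper. Some hypothesis on $C\cap\Lambda$ is necessary, since circles meeting a quasifuchsian limit set in two points can have wild orbit closures \cite[App.~A]{MMO1}. Also, ``closed in $\cC^+$'' cannot be improved to ``closed'' \cite{Zh1}.

McMullen, Mohammadi and Oh asked whether a plane crossing the core of a quasifuchsian manifold is closed or dense there once $|C\cap\Lambda|>2$. Our results give a version of this with dimension in place of cardinality. Generically, no exceptions remain.

\begin{cor}\label{cor:generic}
Consider the quasifuchsian space of a surface of finite type, other than the thrice-punctured sphere. Outside a countable union of proper real analytic subsets, every circle with $\dim_H(C\cap\Lambda)>0$ gives a dense plane.
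\end{cor}

In the absence of cusps, we also control sequences of planes.

\begin{thm}\label{thm:sequence}
Let $\Gamma$ be Zariski dense and convex cocompact. If the circles $C_k$ lie in distinct orbits and $\inf_k\dim_H(C_k\cap\Lambda)>0$, then $\bigcup_k\Gamma C_k$ is dense in $\cC_\Lambda$.
\end{thm}

\paragraph{Beyond geometric finiteness.}
Let $\Lambda_b\subset\Lambda$ be the set of endpoints of geodesic rays that are bounded in $M$.

\begin{thm}\label{thm:general}
Let $\Gamma$ be any Zariski dense Kleinian group, and let $C$ be a circle. Then either $\overline{\Gamma C}\supset\cC_\Lambda$, or $(C\cap\Lambda_b)\setminus\Lambda(\Gamma^C)$ has Hausdorff dimension zero.
\end{thm}

\paragraph{Entropy in place of recurrence.}
Unipotent blowup needs a horocycle to return to the core at a prescribed scale, and positive dimension does not guarantee such a return. We never follow horocycles of the frame bundle in this way.

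Instead, we observe a random circle through small Gaussian noise. Each point of $\HH^3$ determines a shape for the noise. Averaging the information gained over all scales gives a function on $\HH^3$, attached to almost every circle. This function is convex, and invariance of the measure makes it constant along typical geodesics. If one plane contains two such geodesics, the function is constant on an open part of that plane. A formula for its second derivative then shows that the distribution of circles is infinitesimally isotropic. This leaves only dimensions $0$ and $3$, and a separate argument excludes $0$.

\paragraph{Questions.}
Our methods leave the following open.
\begin{enumerate}[label=\arabic*.]
\item In the second case of Theorem~\ref{thm:measure}, is the distribution of circles absolutely continuous?
\item In Theorem~\ref{thm:main}, if $P$ is not dense, must $\Gamma^C$ be finitely generated?
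\end{enumerate}

\paragraph{Notes and references.}
The passage from dimension to an invariant measure follows Furstenberg \cite{Fur} and Misiurewicz \cite{Mis}. Comparing forward and backward entropy is an idea from \cite{MT,EL}. Entropy of smoothed measures is a standard tool in fractal geometry; see \cite{Var}. The derivative formulas we use come from information theory \cite{PV,PP}, and are closely related to Eldan's stochastic localization \cite{Eld}.

For manifolds with Fuchsian ends, Miller \cite{Mil} classifies invariant Radon measures using entropy comparisons. He excludes zero entropy by producing an equivariant field of measures on projectivized tangent spaces, and our exclusion of dimension $0$ uses the same kind of obstruction. The sweeping and isolation arguments in \S\ref{sec:density} are adapted from \cite{MMO1,MMO2}.

\paragraph{Outline of the paper.}
Part~\ref{part:entropy} deals with Problem (II). We construct the convex function in \S\ref{sec:gauss} and prove Theorem~\ref{thm:measure} in \S\ref{sec:entropy}. Part~\ref{part:planes} deals with Problem (I). In \S\ref{sec:density} we give two criteria for density, and in \S\ref{sec:cusp} we show that non-dense planes carry no entropy in the cusps. The remaining theorems are proved in \S\ref{sec:proof}.

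\part{Entropy along planes}\label{part:entropy}

\section{Magnifying a measure through Gaussian noise}\label{sec:gauss}
In this section, we attach a convex function to almost every point of a measure on $V=\mathbb{R}^4$. No dynamics is involved. We write $\ent$ for Shannon entropy, $\mi$ for mutual information, and $|\sigma|$ for the total mass of a measure $\sigma$.

\subsection{Noisy observations}
Let $\cS$ be the symmetric space of positive definite quadratic forms on $V$, with the action $(LS)(z)=S(L^{-1}z)$ of $\mathrm{GL}(V)$. The geodesics through $S$ are the curves $S^{tD}(z)=S(e^{tD}z)$, where $D$ is an $S$-symmetric endomorphism.

Let $\sigma$ be a finite non-atomic measure on $V$ with bounded support, and let $S\in\cS$ and $s\ge0$. Let $W$ have law $\sigma/|\sigma|$, and let $N$ be an independent Gaussian vector with density proportional to $e^{-S(z)/2}$. Set
$$Y=W+e^{-s}N,\qquad F_\sigma(S,s)=|\sigma|\,\mi(W;Y).$$
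Increasing $s$ by $t$ has the same effect on $Y$ as replacing $S$ by $e^{2t}S=S^{t\,\mathrm{Id}}$.

Suppose $\zeta$ is a discrete random variable of finite entropy, with $(W,\zeta)$ independent of $N$. The chain rule gives the identity below. The limit follows from data processing and the lower semicontinuity of mutual information:
\begin{equation}\label{eq:label}
\mi(W;Y)-\mi(W;Y\mid\zeta)=\mi(\zeta;Y)\longrightarrow\mi(\zeta;W)\qquad(s\to\infty).
\end{equation}

Let $\pi$ be the conditional law of $e^s(W-Y)$ given $Y$. This is a random probability measure whose average is the law of $N$. We record three of its features:
\begin{itemize}[topsep=1mm,itemsep=0mm]
\item its mean $v$;
\item its covariance $K$, regarded as an $S$-symmetric endomorphism of $V$;
\item the law $\omega\in\mathrm{Prob}(\mathbb{P}V)$ of the line spanned by the difference of two independent samples from $\pi$.
\end{itemize}
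Since $S(v)+\tr K=\E[S(N)\mid Y]$, all moments of $v$ and $K$ are bounded independently of $\sigma$ and $s$.

\begin{lm}\label{lm:identities}
Let $D$ and $D'$ be commuting $S$-symmetric endomorphisms. Along the geodesic $S^{tD}$ we have
\begin{gather}
\partial_tF_\sigma=|\sigma|\,\E\tr(DK),\label{eq:first}\\
\partial_t\,\E\tr(D'K)=2\,\E\tr(D'DK-D'KDK).\label{eq:second}
\end{gather}
In any $S$-orthonormal coordinates, we also have
\begin{gather}
\E\,v_1^2=1-\E K_{11},\label{eq:fisher}\\
\E\,[v_1^2K_{22}-v_1v_2K_{12}]=\E\,[K_{22}-K_{11}K_{22}+K_{12}^2].\label{eq:minor}
\end{gather}
\end{lm}
\begin{proof}
After rescaling $\sigma$, we may take $s=0$. View $S$ as a matrix, and let $\Sigma$ be the conditional covariance matrix of $W$ given $Y$, so that $K=\Sigma S$. The formulas of Palomar--Verd\'u \cite{PV} and Payar\'o--Palomar \cite[Thm.~2]{PP} state that
$$d\,\mi(W;Y)=\tfrac12\tr(\E\Sigma\cdot dS),\qquad d\,\E\Sigma=-\E[\Sigma\cdot dS\cdot\Sigma].$$
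In $S$-orthonormal coordinates $S^{tD}=e^{2tD}$, and we obtain \eqref{eq:first} and \eqref{eq:second}.

Let $p=e^u$ be the density of $Y$. Differentiating under the integral gives $\nabla u=v$ and $\nabla^2u=K-\mathrm{Id}$. Now \eqref{eq:fisher} is the identity $\int\partial_1(pu_1)=0$. Similarly, the integral of $\partial_1(pu_1u_{22})-\partial_2(pu_1u_{12})$ vanishes, so
$$\E\,[u_1^2u_{22}-u_1u_2u_{12}+u_{11}u_{22}-u_{12}^2]=0.$$
Combined with \eqref{eq:fisher}, this is \eqref{eq:minor}. There are no boundary terms, as $p$ has Gaussian decay and the derivatives of $u$ grow at most linearly.
\end{proof}

By \eqref{eq:first}, the function $F_\sigma/|\sigma|$ is Lipschitz on $\cS$, with a constant independent of $\sigma$ and $s$.

An \emph{observable} is a continuous function $\psi(v,K,\omega)$ bounded by a polynomial in $(v,K)$. Given one, write $\Psi_\sigma(S,s)=|\sigma|\,\E\,\psi(v,K,\omega)$.

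\begin{lm}\label{lm:stable}
\begin{enumerate}
\item On compact subsets of $\cS$, the functions $\Psi_\sigma(\cdot,s)/|\sigma|$ are bounded and equicontinuous, uniformly in $\sigma$ and $s$.
\item For each $S$, we have $\Psi_{\sigma_1+\sigma_2}-\Psi_{\sigma_1}-\Psi_{\sigma_2}\to0$ as $s\to\infty$.
\end{enumerate}
\end{lm}
\begin{proof}
Consider random measures $\pi,\pi'$ of the above kind, for nearby forms. Suppose they are coupled so that the expected total variation distance $\E\|\pi-\pi'\|$ is small. Their averages are Gaussian, so $\E\int(1+|z|^2)\,d|\pi-\pi'|$ is small by Cauchy--Schwarz. Also $\|\omega-\omega'\|\le2\|\pi-\pi'\|$. Hence the two triples are close in probability, and by the moment bounds the expectations of $\psi$ are close. It remains to find such couplings.

For (1), nearby forms give Gaussian laws that are close in total variation. The joint laws of $(W,Y)$ are then equally close. Couple them so that the two observations agree with high probability.

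For (2), let $\zeta\in\{1,2\}$ record the summand from which $W$ is drawn, and let $\pi'$ be obtained by conditioning on $(Y,\zeta)$. The expected relative entropy of $\pi'$ with respect to $\pi$ is $\mi(W;\zeta\mid Y)=\mi(\zeta;W)-\mi(\zeta;Y)$. This tends to $0$ by \eqref{eq:label}, and Pinsker's inequality applies.
\end{proof}

\subsection{The potential}
Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$, and set $\avg_sf(s)=\lim_{\mathcal U}\frac1n\int_0^nf(s)\,ds$.

\begin{prop}\label{prop:potential}
Let $\nu$ be a non-atomic $\sigma$-finite measure on $V$. For $\nu$-almost every $w$, there are probability measures on the space of triples $(v,K,\omega)$, whose expectations $\E_{w,S}$ depend continuously on $S$, and a function $\phi_w:\cS\to\mathbb R$, such that
\begin{align}
\avg_s\Psi_\sigma(S,s)&=\int\E_{w,S}\,\psi\;d\sigma(w),\notag\\
\avg_s\,[F_\sigma(S',s)-F_\sigma(S,s)]&=\int[\phi_w(S')-\phi_w(S)]\,d\sigma(w)\label{eq:potential}
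\end{align}
for all finite $\sigma\ll\nu$ with bounded support. These objects are unique almost everywhere, $\phi_w$ up to an additive constant. In particular, they are equivariant under linear maps that preserve the class of $\nu$. For almost every $w$ and all $S$, the following hold.
\begin{enumerate}
\item We have $\E_{w,S}K=\E_{w,S}K^2$, and \eqref{eq:fisher} and \eqref{eq:minor} hold for $\E_{w,S}$.
\item The function $\phi_w$ is Lipschitz, uniformly in $w$. It is convex along geodesics, and at $t=0$,
$$\partial_t^2\phi_w(S^{tD})=\E_{w,S}\|DK-KD\|^2,$$
where the norm is the Hilbert--Schmidt norm defined by $S$.
\item The number $\Delta(w)=\E_{w,S}\tr K$ does not depend on $S$, and $\lim_{\mathcal U}F_\sigma(S,n)/n=\int\Delta\,d\sigma$.
\item The measure $\omega_w=\E_{w,S}[\mathbf 1_{K=0}\,\omega]$ on $\mathbb PV$ does not depend on $S$.
\end{enumerate}
\end{prop}
\begin{proof}
The two left-hand sides are additive in $\sigma$, by Lemma~\ref{lm:stable} and \eqref{eq:label}. They are bounded by a multiple of $|\sigma|$, and their modulus of continuity in the forms is proportional to $|\sigma|$. Apply the Radon--Nikodym theorem for countable dense sets of forms and observables, and extend by continuity. The moment bounds give tightness, so the resulting functionals are probability measures.

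The same reasoning gives a localization principle. Suppose a linear identity or inequality between these averages holds for all $\sigma$ and depends continuously on some parameters. Then it holds for almost every $w$, for all values of the parameters at once.

(1) Take $D=\mathrm{Id}$ in \eqref{eq:second}. It shows that $2\,\E\tr(D'(K-K^2))$ is the $s$-derivative of a bounded function, so its average is zero. The other two identities localize directly.

(2) Integrate \eqref{eq:first} and \eqref{eq:second} in $t$. By equicontinuity, $\avg_s$ commutes with these integrals. After localizing, we obtain
$$\partial_t^2\phi_w=2\,\E_{w,S}\tr(D^2K-DKDK).$$
By (1) we may replace $D^2K$ by $D^2K^2$, which gives the stated formula.

(3) The limit formula is \eqref{eq:first} with $D=\mathrm{Id}$. Its left-hand side does not depend on $S$, because $F_\sigma$ is Lipschitz in $S$.

(4) Write $\omega_{w,S}$ for this measure, and suppose $S<S'\le RS$. An observation with form $S'$ is equivalent to the observation $Y$ together with a second one, $Y'$, with form $S'-S$ and independent noise. Let $K'$ and $\omega'$ be computed after both observations.

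By the law of total variance, $\E[\tr K'\mid Y]\le R\tr K$. By the capacity bound for Gaussian channels, the information that $Y'$ gives about $W$, given the value of $Y$, is at most $\frac12R\tr K$. Pinsker's inequality then gives $\E[\|\omega-\omega'\|\mid Y]=O(\sqrt{R\tr K})$.

Put $\chi_\epsilon=\max(0,1-\tr K/\epsilon)$. For a continuous function $f:\mathbb PV\to[0,1]$, these estimates localize to
$$\E_{w,S}[\chi_\epsilon\,\omega(f)]\le\E_{w,S'}[\chi_{\sqrt\epsilon}\,\omega(f)]+O_R(\sqrt\epsilon).$$
Letting $\epsilon\to0$ gives $\omega_{w,S}\le\omega_{w,S'}$. On the other hand, multiplying $S$ by a constant only shifts $s$, so it does not change $\omega_{w,S}$. Any form is smaller than some multiple of any other, and (4) follows.
\end{proof}

\subsection{Measures on the space of circles}
Equip $V$ with a form $\langle\cdot,\cdot\rangle$ of signature $(3,1)$, so that $G=\psl(2,\mathbb C)$ acts linearly on $V$. Then $\HH^3$ is a sheet of the hyperboloid $\langle z,z\rangle=-1$, and $S^2$ is the set of null lines. The space of oriented circles is
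$$\cC=\{w\in V:\langle w,w\rangle=1\}.$$
The circle of $w$ consists of the null lines in $w^\perp$, and it bounds the plane $P_w=\HH^3\cap w^\perp$.

For $z\in\HH^3$, set $S_z(y)=\langle y,y\rangle+2\langle y,z\rangle^2$. The map $z\mapsto S_z$ is $G$-equivariant. It sends geodesics to geodesics, since the infinitesimal translations along geodesics through $z$ are $S_z$-symmetric. Thus $\phi_w(z):=\phi_w(S_z)$ is a convex Lipschitz function on $\HH^3$.

\begin{prop}\label{prop:isotropy}
Suppose $\nu$ is carried by $\cC$. For almost every $w$, the following hold.
\begin{enumerate}
\item The measure $\omega_w$ is carried by $\mathbb P(w^\perp)$.
\item If $\omega_w=0$, and $\phi_w$ is constant along each of two distinct complete geodesics in $P_w$, then $\Delta(w)=3$.
\end{enumerate}
\end{prop}
\begin{proof}
For $w',w''\in\cC$ we have $\langle w'-w'',w'+w''\rangle=0$. So if $\sigma$ is supported in a small ball about $w_1\in\cC$, all differences of points in its support are nearly parallel to $w_1^\perp$. Apply this to a countable basis of balls. For almost every $w$ and all $S$, we find that $\E_{w,S}$-almost surely, $\omega$ is carried by $\mathbb P(w^\perp)$ and the image of $K$ lies in $w^\perp$. This proves (1).

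Suppose $\phi_w$ is equal to $c$ along a geodesic. From any point of $\HH^3$, follow a ray asymptotic to that geodesic. Along the ray $\phi_w$ is convex and tends to $c$, so it is nonincreasing. Hence $c$ is the minimum of $\phi_w$. The set where the minimum is attained is convex. Under the hypothesis of (2), it therefore contains a neighborhood in $P_w$ of some point $z$.

We now compute with $\E=\E_{w,S_z}$. By Proposition~\ref{prop:potential}(2), $K$ almost surely commutes with the infinitesimal translations of $P_w$ through $z$. These generate $\mathfrak{so}(2,1)$, which acts irreducibly on $w^\perp$. Since $K$ is symmetric with image in $w^\perp$, it is a scalar $\kappa$ on $w^\perp$ and vanishes on the $S_z$-orthogonal complement. Moreover, $\kappa>0$ almost surely, because $\omega_w=0$.

Choose the first two coordinate vectors in $w^\perp$. By Proposition~\ref{prop:potential}(1) and \eqref{eq:minor},
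$$\E[\kappa v_1^2]=\E[\kappa-\kappa^2]=0.$$
So $v_1=0$ almost surely. Now \eqref{eq:fisher} gives $\E\kappa=1$, and $\Delta(w)=3$.
\end{proof}

\section{Invariant measures with entropy along planes}\label{sec:entropy}
In this section, we prove Theorem~\ref{thm:measure} in a form that does not require ergodicity. The Kleinian group $\Gamma$ is arbitrary.

\subsection{Definition and first properties}
Let $w_0\in\cC$ be the circle $\hat{\mathbb R}$. Let $a_t$ be the map $z\mapsto e^tz$, put $a=a_1$, and fix a point $o$ on its axis. The space $w_0^\perp$ has a basis $e_+,e_0,e_-$ of eigenvectors of $a_t$, with eigenvalues $e^t,1,e^{-t}$. The vectors $e_\pm$ are null. A frame $g\in G$ has circle $gw_0$, and its geodesic $t\mapsto ga_to$ has endpoints $g^\pm=g[e_\pm]$ on this circle. The frame flow on $\Gamma\backslash G$ is right multiplication by $a_t$.

Let $\mu$ be a finite $a$-invariant measure on $\Gamma\backslash G$. Let $Z$ be a compact set visited by almost every forward orbit, and choose a Borel lift $g:Z\to G$ with bounded image. Let $r(x)\ge0$ be the first integer with $xa^{r(x)}\in Z$, and extend the lift by
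$$g(x)=g(xa^{r(x)})\,a^{-r(x)}.$$
Define $w(x)\in\cC$ and $\gamma_n(x)\in\Gamma$, for $n\in\mathbb Z$, by
$$w(x)=g(x)w_0,\qquad g(x)a^n=\gamma_n(x)\,g(xa^n).$$
Then $w$ is bounded, $\gamma_1=1$ outside $Z$, and
\begin{equation}\label{eq:cocycle}
\gamma_{n+m}(x)=\gamma_n(x)\gamma_m(xa^n),\qquad w(xa^n)=\gamma_n(x)^{-1}w(x).
\end{equation}

The geodesic of $g(x)$ passes within bounded distance of $o$ at time $r(x)$. It passes within bounded distance of $\gamma_n(x)o$ after a further time
$$\ell_n(x)=n+r(xa^n)-r(x).$$
The function $\ell_n$ is a Birkhoff sum of $\ell_1$, which equals the return time on $Z$ and vanishes elsewhere. By Kac's formula, $\int f\ell_n\,d\mu=n\int f\,d\mu$ for every bounded invariant function $f$.

Since $\sum_\gamma e^{-3d(o,\gamma o)}<\infty$, every random element $\gamma$ of $\Gamma$ satisfies
\begin{equation}\label{eq:growth}
\ent(\gamma)\le3\,\E\,d(o,\gamma o)+O(1).
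\end{equation}
In particular, $\gamma_n$ has finite entropy. Write $\ent_\mu$ for $|\mu|$ times the entropy computed with $\mu/|\mu|$, and set
$$h^\pm(\mu)=\lim_{n\to\infty}\frac1n\,\ent_\mu(\gamma_{\pm n}\mid w).$$
The limits exist because the sequences are subadditive, by \eqref{eq:cocycle}. We say that $\mu$ has \emph{positive entropy along planes} if $h^+(\mu)>0$ for some choice of $Z$ and $g$. The \emph{distribution of the tangent plane} is the law of $w$.

For an invariant set $\Omega$, write $h^\pm(\Omega)=h^\pm(\mu|_\Omega)$. Conditioning on a partition into two sets changes entropy by at most $\log2$. So $h^\pm$ is finitely additive on invariant sets.

\begin{lm}\label{lm:branch}
Let $\Omega$ be invariant with $h^+(\Omega)>0$. Then, for a set of $w$ of positive measure, the conditional law of $g(x)^+$ given $x\in\Omega$ and $w(x)=w$ is not purely atomic. The same holds for $h^-$ and $g(x)^-$.
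\end{lm}
\begin{proof}
Suppose these laws are purely atomic, and let $\epsilon>0$. Outside a set $\Omega_\epsilon$ of measure less than $\epsilon$, the endpoint $g(x)^+$ takes at most $n_\epsilon$ values for each value of $w(x)$. The endpoint and the integer $\ell_n$ determine $\gamma_n$ up to boundedly many choices. Since $\ell_n\ge0$ has mean $n$, its entropy is $O(\log n)$. Using \eqref{eq:growth} on $\Omega_\epsilon$, we get
$$\ent_{\mu|_\Omega}(\gamma_n\mid w)\le O_\epsilon(\log n)+3\int_{\Omega_\epsilon}\ell_n\,d\mu.$$
The ergodic averages $\ell_n/n$ are uniformly integrable. Letting $n\to\infty$ and then $\epsilon\to0$ gives $h^+(\Omega)=0$. The backward case is identical.
\end{proof}

\subsection{Symmetry of entropy}
In this subsection, assume that the law of $w$ has no atoms. Let $\nu$ be a finite measure equivalent to the sum of its $\Gamma$-translates, and apply Proposition~\ref{prop:potential} to $\nu$. Define
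$$\lambda(x)=\frac{d}{dt}\Big|_{t=0}\phi_{w(x)}(g(x)a_to).$$
By equivariance, $\lambda(xa^n)$ is the derivative of the same function at $t=n$. Convexity gives $\lambda(xa)\ge\lambda(x)$. As $\lambda$ is bounded and $\mu$ is invariant, equality holds almost everywhere. Hence $\phi_{w(x)}$ is affine along the geodesic of $g(x)$, with slope $\lambda(x)$.

\begin{lm}\label{lm:balance}
For every invariant set $\Omega$, we have $\int_\Omega\lambda\,d\mu=h^-(\Omega)-h^+(\Omega)$.
\end{lm}
\begin{proof}
We may assume that $\mu=\mu|_\Omega$ and $|\mu|=1$. Fix $n>0$. Let $W=w(x)$, and let $Y$ be its observation with form $S_o$ at scale $s$. Let $\sigma_\gamma$ be the image under $w$ of the restriction of $\mu$ to $\{\gamma_n=\gamma\}$. Then
$$\sum_\gamma F_{\sigma_\gamma}(S_o,s)=\mi(W;Y\mid\gamma_n).$$
By invariance of $\mu$, the pair $(\gamma_n^{-1}W,\gamma_n^{-1})$ has the same law as $(W,\gamma_{-n})$. Therefore
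$$\sum_\gamma F_{\sigma_\gamma}(S_{\gamma o},s)=\sum_\gamma F_{\gamma^{-1}_*\sigma_\gamma}(S_o,s)=\mi(W;Y\mid\gamma_{-n}).$$
Subtract the first sum from the second. By \eqref{eq:label} and the equality $\ent(\gamma_n)=\ent(\gamma_{-n})$, the difference tends to $\ent(\gamma_{-n}\mid w)-\ent(\gamma_n\mid w)$ as $s\to\infty$.

The terms of the difference are $O(|\sigma_\gamma|\,d(o,\gamma o))$, which is summable. We may thus apply \eqref{eq:potential} term by term, and obtain
\begin{align*}
\ent(\gamma_{-n}\mid w)-\ent(\gamma_n\mid w)&=\int[\phi_{w(x)}(\gamma_n(x)o)-\phi_{w(x)}(o)]\,d\mu\\
&=\int\lambda\ell_n\,d\mu+O(1)=n\int\lambda\,d\mu+O(1).
\end{align*}
Divide by $n$ and let $n\to\infty$.
\end{proof}

\begin{prop}\label{prop:symmetry}
We have $\lambda=0$ almost everywhere. Consequently, $h^+(\Omega)=h^-(\Omega)$ for every invariant set $\Omega$.
\end{prop}
\begin{proof}
Suppose $\Omega=\{\lambda<0\}$ has positive measure. Then $h^+(\Omega)>0$ by Lemma~\ref{lm:balance}. By Lemma~\ref{lm:branch}, we can find typical points $x,x'\in\Omega$ with the same circle $w$ and different forward endpoints. The function $\phi_w$ tends to $-\infty$ along both forward rays. But the segments joining far points of these rays all cross a fixed compact set, on which $\phi_w$ is bounded below. This contradicts convexity. The set $\{\lambda>0\}$ is handled in the same way, using $h^-$ and backward rays.
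\end{proof}

\subsection{The dichotomy for measures}
The \emph{upper entropy dimension} of a bounded random vector is the upper limit, as $\rho\to0$, of the entropy of the grid cube of side $\rho$ containing it, divided by $\log(1/\rho)$. When the limit exists, it is called the entropy dimension.

\begin{thm}\label{thm:measure2}
Suppose $h^+(\mu)>0$. Then at least one of the following holds:
\begin{enumerate}
\item There is $w_1\in\cC$ such that the set $\{x\in Z:w(x)=w_1\}$ has positive measure, and the law of $g(x)^+$ on this set is not purely atomic.
\item There is a set $\Omega_1\subset Z$ of positive measure such that, on each of its subsets of positive measure, the law of $w$ has upper entropy dimension $3$.
\end{enumerate}
\end{thm}
\begin{proof}
The set of $x$ for which $w(x)$ is an atom of the law of $w$ is invariant modulo null sets. If $h^+$ is positive on this set, Lemma~\ref{lm:branch} gives (1). Here we may restrict to $Z$, since $w(x)$ and $g(x)^+$ do not change when $x$ is moved to its next visit to $Z$. Otherwise, we pass to the complement and assume that the law of $w$ has no atoms.

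We first deal with the measures $\omega_w$. By equivariance, $\int g(x)^{-1}_*\omega_{w(x)}\,d\mu(x)$ is a finite $a$-invariant measure on $\mathbb P(w_0^\perp)$. By Poincar\'e recurrence, it is carried by the three points $[e_+],[e_0],[e_-]$. So, modulo null sets, the set $\{\omega_{w(x)}\ne0\}$ is the union of the three invariant sets
$$\Omega_*=\{x:g(x)[e_*]\text{ is an atom of }\omega_{w(x)}\},\qquad *\in\{+,0,-\}.$$
On $\Omega_+$, the endpoint $g(x)^+$ takes countably many values for each $w$. The same is true on $\Omega_0$, because $w(x)$ and $g(x)[e_0]$ determine the pair $\{g(x)^+,g(x)^-\}$. So $h^+(\Omega_+)=h^+(\Omega_0)=0$ by Lemma~\ref{lm:branch}. Likewise $h^-(\Omega_-)=0$, and then $h^+(\Omega_-)=0$ by Proposition~\ref{prop:symmetry}.

It follows that $h^+$ is positive on the invariant set $\{\omega_{w(x)}=0\}$. By Lemma~\ref{lm:branch}, there is a set of $w$ of positive measure such that $\omega_w=0$ and $P_w$ contains two distinct typical geodesics. The function $\phi_w$ is constant along both, since $\lambda=0$. Proposition~\ref{prop:isotropy} now gives $\Delta(w)=3$.

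Thus the invariant set $\{\Delta(w(x))=3\}$ has positive measure. Let $\Omega_1$ be its intersection with $Z$. If $\sigma$ is the normalized law of $w$ on a subset of $\Omega_1$, then $\lim_{\mathcal U}F_\sigma(S_o,n)/n=3$.

Finally, $F_\sigma(S_o,n)$ is at most the entropy of the cube of side $e^{-n}$ containing $W$, plus a constant. Indeed, once that cube is known, the ratio of signal to noise is bounded. Since $\dim\cC=3$, we obtain (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
If the law of $w$ has an atom $w_1$, then $w(x)\in\Gamma w_1$ almost surely, by ergodicity. Otherwise, the preceding proof and ergodicity give $\Delta(w(x))=3$ almost everywhere. This holds for every choice of $\mathcal U$, so the entropy dimension exists and equals $3$.
\end{proof}

\part{Geodesic planes in a geometrically finite manifold}\label{part:planes}

\section{Two criteria for density}\label{sec:density}
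In this section, we draw topological consequences from the two cases of Theorem~\ref{thm:measure2}. Let $\Gamma$ be any Zariski dense Kleinian group. We identify a set of circles with its preimage in $\cC$. A closed $\Gamma$-invariant set $\cX$ of circles is called \emph{proper} if it does not contain $\cC_\Lambda$. We use two known facts.

\begin{enumerate}
\item[(A)] The circles of a proper set do not cover any nonempty open subset of $\Lambda$ \cite[Cor.~4.2]{MMO1}.
\item[(B)] Let $\Gamma_0$ be a nonelementary Fuchsian group preserving a disk. The $\Gamma_0$-orbit of a horocycle based at a hyperbolic fixed point is dense in the set of all horocycles based at points of $\Lambda(\Gamma_0)$ \cite{Dal}.
\end{enumerate}

\begin{lm}\label{lm:full}
Let $\cX$ be proper, and let $\mu$ be as in \S\ref{sec:entropy}, with $w(x)\in\cX$ almost everywhere. Then case (2) of Theorem~\ref{thm:measure2} does not occur.
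\end{lm}
\begin{proof}
Suppose it does. Shrink $\Omega_1$ so that $w(\Omega_1)$ lies in a compact part of one chart of $\cC$, and use dyadic cubes in this chart. Choose a compact set $Z'$ whose complement has measure less than $\mu(\Omega_1)/20$.

Fix $m\ge2$. The entropy of the cube of level $j+m$, given the cube of level $j$, is at most $3m\log2$. Since the upper entropy dimension is $3$, this bound is approached along a sequence $j\to\infty$. By Pinsker's inequality, the mass of most cubes of such a level is almost uniformly distributed among their $2^{3m}$ subcubes.

Hence, for large $j$ in this sequence, at least a tenth of the points $x\in\Omega_1$ have the following property. The circle $w(x)$ lies in the concentric half-size copy of its cube of level $j$, and all $2^{3m}$ subcubes of that cube meet $\cX$. Put $n=\lfloor j\log2\rfloor$. By invariance of $\mu$, one of these points also satisfies $xa^n\in Z'$. By recurrence we may assume that $g(x)^+\in\Lambda$. Write $g(x)a^n=\gamma g_m$, with $\gamma\in\Gamma$ and $g_m$ in a fixed compact subset of $G$.

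There is $c>0$, independent of $m$, such that for $|t|\le c$ the circle $g(x)(w_0+te^{-n}e_-)$ lies in the cube. It is therefore within $O(2^{-m}e^{-n})$ of a point $w'\in\cX$. Since $(g(x)a^n)^{-1}$ has norm $O(e^n)$, we get
$$\gamma^{-1}w'=g_m\bigl(w_0+te_-+O(2^{-m})\bigr).$$
Let $m\to\infty$ along a subsequence with $g_m\to g_\infty$. Then $g_\infty(w_0+te_-)\in\cX$ for all $|t|\le c$, and $g_\infty^+\in\Lambda$. The circles $w_0+te_-$ cover a neighborhood of $[e_+]$, because $\langle e_+,e_-\rangle\ne0$. This contradicts (A).
\end{proof}

\begin{lm}\label{lm:isolation}
Let $\cX$ be proper, and let $C_0$ be a circle with nonelementary stabilizer. Suppose that $C_k\in\cX$ and $C_k\to C_0$. Assume one of the following:
\begin{enumerate}
\item The circle $C_0$ separates $\Lambda$.
\item There are points $p_k,q_k\in C_k\cap\Lambda$ converging to distinct points $p,q$, and both components of $C_0\setminus\{p,q\}$ meet $\Lambda(\Gamma^{C_0})$.
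\end{enumerate}
Then $C_k=C_0$ for all large $k$.
\end{lm}
\begin{proof}
Suppose that $C_k\ne C_0$ for all $k$ in a subsequence. Let $\Gamma_0\subset\Gamma^{C_0}$ be the subgroup preserving each side of $C_0$. Let $\xi$ be a fixed point of a hyperbolic element of $\Gamma_0$, and consider the circle orthogonal to $C_0$ through both fixed points of that element. For large $k$, the circle $C_k$ crosses it at a point $z_k(\xi)$ tending to $\xi$.

We claim that there are such a point $\xi$ and an open disk $B$ bounded by $C_0$, with $B\cap\Lambda\neq\varnothing$, such that $z_k(\xi)\in B$ for infinitely many $k$.

In case (1), take three choices of $\xi$. At most two of the points $z_k(\xi)$ lie on $C_0$, and both sides of $C_0$ meet $\Lambda$. The claim follows.

In case (2), we may assume that $C_0$ does not separate $\Lambda$. Then $\Lambda\subset\overline B$ for one side $B$, and $B$ meets $\Lambda$ by Zariski density. The set $C_k\setminus\overline B$ is connected and avoids $p_k$ and $q_k$. So one of the two arcs of $C_k$ between these points lies in $\overline B$. Along a subsequence, these arcs converge to an arc of $C_0$ between $p$ and $q$. Its interior contains three hyperbolic fixed points, and we conclude as before.

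Now choose coordinates in which $B$ is the upper half plane, $\xi=0$, and the hyperbolic element is $z\mapsto\rho z$ with $\rho>1$. Then $z_k(\xi)=i\epsilon_k$ with $\epsilon_k\to0^+$. Expand $C_k$ by the power of $\rho$ that brings $\epsilon_k$ into $[1,\rho)$. A subsequence of the resulting circles converges to a horizontal line in $B$, which is a horocycle based at $\infty$. By (B), the set $\cX$ contains all horizontal lines in $B$. They cover $B\cap\Lambda$, contradicting (A).
\end{proof}

\section{Non-dense planes in a cusp}\label{sec:cusp}
In this section, $\Gamma$ is Zariski dense and geometrically finite. We show that a plane in a proper set has boundedly many ways to leave a cusp, unless it shares that cusp.

We use the upper half space model, with a parabolic fixed point at $\infty$. If the cusp has rank two, then $\hull(\Lambda)$ contains a horoball based at $\infty$.

If the cusp has rank one, we take its stabilizer to be generated by $z\mapsto z+1$. Then $\Lambda\setminus\{\infty\}$ is compact modulo translations, so it lies in a smallest closed horizontal strip. Both boundary lines of the strip meet $\Lambda$, and they are distinct by Zariski density. Above some height, $\hull(\Lambda)$ coincides with the slab over this strip.

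In particular, a support plane that touches $\hull(\Lambda)$ deep in a cusp must be a face of such a slab. It is then invariant under the corresponding parabolic element.

\begin{prop}\label{prop:cusp}
Let $\cX$ be proper, and let $\infty$ be a parabolic fixed point. There is a constant $L$ such that every $C\in\cX$ satisfies one of the following:
\begin{enumerate}
\item The circle $C$ is invariant under a parabolic element of $\Gamma$ fixing $\infty$.
\item The set $(C\cap\Lambda)\setminus\{\infty\}$ is covered by two sets of Euclidean diameter at most $L$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose $C_k\in\cX$ violates both conditions with $L=k$.

\emph{Rank two.} If some $C_k$ is a line, its direction is irrational for the lattice of translations. Otherwise, the radii of the $C_k$ tend to infinity. In that case, translate each $C_k$ so that a point with a fixed irrational tangent direction lies in a fundamental parallelogram, and pass to a limit. Either way, $\cX$ contains a line of irrational direction. It then contains all parallel lines, contradicting (A).

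\emph{Rank one.} The circle $C_k$ is not a horizontal line, and it meets the strip in at most two components. So one component $J_k$ has diameter $b_k\to\infty$. For large $k$, this is an arc with its endpoints on the boundary of the strip. After passing to a subsequence and changing coordinates by a map $z\mapsto\pm z+c$, we may assume that the lower boundary is $\mathbb R$ and contains an endpoint of $J_k$.

Let $d_k>0$ be the greatest height on $J_k$. As $J_k$ is a circular arc or a segment, it is a graph with slope $O(d_k/b_k)$. Hence, for any $q\in\mathbb R$, the integer translates of $J_k$ cross the vertical line through $q$ at a set of heights that is $o(d_k)$-dense in $[0,d_k]$.

We choose $q\in\mathbb R\cap\Lambda$ so that a geodesic ray to $q$ is bounded in $M$. If the stabilizer of $\hat{\mathbb R}$ is nonelementary, take one of its hyperbolic fixed points. Otherwise any $q\in\mathbb R\cap\Lambda$ will do. Indeed, the geodesic from $\infty$ to $q$ lies in $\hull(\Lambda)$ and in the support plane over $\mathbb R$. It cannot go deep into a horoball at another parabolic point, as the stabilizer would then be nonelementary.

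Let $f_k(z)=(z-q)/d_k$. The points at height $d_k$ above $q$ project to a bounded subset of $M$. So along a subsequence there are $\gamma_k\in\Gamma$ with $\gamma_kf_k^{-1}\to g\in G$. For each $t\in[0,1]$, suitable integer translates of $C_k$ are mapped by $f_k$ to circles converging to the line $\{\operatorname{Im}z=t\}$. Thus the images under $g$ of all these lines belong to $\cX$.

On the other hand, $g^{-1}\Lambda=\lim f_k\Lambda$ contains $0$ and lies in the closed upper half plane, together with $\infty$. So the circles of $\cX$ cover a neighborhood of $g(0)$ in $\Lambda$, contradicting (A).
\end{proof}

\section{From dimension to density}\label{sec:proof}
In this section, we prove Theorem~\ref{thm:main} and then deduce the other results stated in the introduction. Let $\mathrm{RF}M\subset\Gamma\backslash G$ be the closed set of frames with both endpoints in $\Lambda$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
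Assume that $\cX=\overline{\Gamma C}$ is proper. Let $J\subset C$ be a closed arc disjoint from $\Lambda(\Gamma^C)$, and let $Q$ be the set of non-parabolic points of $J\cap\Lambda$. There are only countably many parabolic points, so it suffices to show that every such $Q$ has upper box dimension zero.

Suppose not. Shrinking $J$, we may assume that there is a point $q\in(C\cap\Lambda)\setminus J$. There are $s>0$, integers $n_k\to\infty$, and $e^{-n_k}$-separated sets $Q_k\subset Q$ with $|Q_k|\ge e^{sn_k}$.

For $p\in Q$, choose a frame $g_p$ with circle $C$, for a fixed orientation of $C$, and with $g_p^+=p$ and $g_p^-=q$. These frames can be taken in a compact subset of $G$. Let $x_p\in\mathrm{RF}M$ be the image of $g_p$, and set
$$\cY=\{x_pa^j:p\in Q,\ j\ge0\},\qquad\mu_k=\frac1{n_k|Q_k|}\sum_{p\in Q_k}\sum_{j=0}^{n_k-1}\delta_{x_pa^j}.$$
Pass to a subsequence so that $\mu_k$ converges vaguely to an $a$-invariant measure $\mu$ on $\mathrm{RF}M$. At this point $\mu$ could be zero.

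Choose an invariant family of open horoballs at the parabolic points, at mutual distance greater than $1$, that contain none of the points $g_po$. Choose them also so that $\mu$ gives no mass to the frames based on their boundaries. Let $Z$ be the compact set of frames in $\mathrm{RF}M$ based outside these horoballs. Every orbit in $\mathrm{RF}M$ with non-parabolic forward endpoint visits $Z$ infinitely often. This includes the orbits in $\cY$ and, by recurrence, $\mu$-almost every orbit.

Choose a lift $g:Z\to G$ with bounded image that is continuous outside a closed $\mu$-null set. Define $w$ and $\gamma_n$ as in \S\ref{sec:entropy}.

\medskip
\noindent\textbf{Step 1.} \emph{There is $L$ such that, for each value of $w$, the function $\gamma_1$ takes at most $L$ values on $\cY$.}

Outside $Z$ we have $\gamma_1=1$. Points of $Z$ with bounded return time contribute finitely many values. So consider $x\in\cY\cap Z$ with a long return time. Until it returns, the geodesic of $g(x)$ stays in one horoball. This horoball belongs to a finite list, because $g(x)$ is bounded. Choose coordinates in which it is the region above height $1$.

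Write $g(x)=\beta g_pa^j$ with $\beta\in\Gamma$, so that the circle of $g(x)$ is $\beta C$. Suppose $\beta C$ satisfies condition (1) of Proposition~\ref{prop:cusp}. Then $\beta^{-1}(\infty)$ belongs to $\Lambda(\Gamma^C)$, so it lies at a definite distance from $J$. The ray from $g_po$ to $p$ spends a bounded time in any horoball that is based at such a point and does not contain $g_po$. This is impossible when the return time is long.

Hence $\beta C$ satisfies condition (2). The endpoint $g(x)^+$ lies in one of two sets of bounded diameter, determined by $w(x)$ and the horoball. The geodesic leaves the horoball within bounded distance of the point at height $1$ above $g(x)^+$. So $\gamma_1(x)o$ lies in one of two balls of bounded radius, and the claim follows.

By \eqref{eq:cocycle}, the function $\gamma_m$ takes at most $L^m$ values on $\cY$ for each value of $w$.

\medskip
\noindent\textbf{Step 2.} \emph{We have $h^+(\mu)\ge s$.}

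Let $p$ be uniformly distributed in $Q_k$, and put $x=x_p$ and $n=n_k$. We have $g(x)=\beta g_p$, with $\beta$ in a fixed finite set. The point $\beta^{-1}\gamma_n(x)o$ lies within bounded distance of $g_pa_to$ for some $t\ge n$. It therefore determines $p$ up to boundedly many choices. As $w(x)$ is determined by $\beta$,
\begin{equation}\label{eq:start}
\ent(\gamma_n(x)\mid w(x))\ge sn-O(1).
\end{equation}

Fix $m$. For each $0\le i<m$, factor $\gamma_n$ into blocks of length $m$ starting at times $j\equiv i\pmod m$, with two shorter blocks at the ends. The circle $w(xa^j)$ is determined by $w(x)$ and the earlier blocks. So the chain rule and Step 1 give
$$\ent(\gamma_n(x)\mid w(x))\le2m\log L+\sum_{0\le j<n,\ j\equiv i}\ent\bigl(\gamma_m(xa^j)\mid w(xa^j)\bigr).$$
Average over $i$, and use that conditional entropy is concave in the measure. With \eqref{eq:start}, we obtain
\begin{equation}\label{eq:blocks}
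\liminf_{k\to\infty}\ent_{\mu_k}(\gamma_m\mid w)\ge sm.
\end{equation}

We now pass to the limit. The set $Z_m=\bigcup_{j=0}^{m-1}Za^{-j}$ is compact, and its boundary in $\mathrm{RF}M$ is $\mu$-null. Outside $Z_m$ we have $\gamma_m=1$, so
$$\ent_{\mu_k}(\gamma_m\mid w)\le\log2+\ent_{\mu_k|Z_m}(\gamma_m\mid w).$$
The map $(w,\gamma_m)$ is continuous at $\mu$-almost every point. Hence its laws under $\mu_k|Z_m$ converge weakly to its law under $\mu|Z_m$.

Let $\Phi\subset\Gamma$ be finite. Let $\gamma_m^\Phi$ be equal to $\gamma_m$ when $\gamma_m\in\Phi$, and to an extra symbol otherwise. By Step 1,
$$\ent_{\mu_k|Z_m}(\gamma_m\mid w)\le\ent_{\mu_k|Z_m}(\gamma_m^\Phi\mid w)+\mu_k\bigl(Z_m\cap\{\gamma_m\notin\Phi\}\bigr)\,m\log L.$$
For a finite alphabet, conditional entropy is upper semicontinuous under weak convergence. Let $k\to\infty$, and then let $\Phi$ exhaust $\Gamma$. From \eqref{eq:blocks} we obtain
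$$sm-\log2\le\ent_{\mu|Z_m}(\gamma_m\mid w)\le\ent_\mu(\gamma_m\mid w).$$
This holds for all $m$. So $\mu\ne0$ and $h^+(\mu)\ge s$.

\medskip
\noindent\textbf{Step 3.} \emph{The contradiction.}

We have $w(x)\in\cX$ almost everywhere. By Lemma~\ref{lm:full}, we are in case (1) of Theorem~\ref{thm:measure2}. Let $C_0$ be the circle of $w_1$, and let $Z_1=\{x\in Z:w(x)=w_1\}$.

Almost every $x\in Z_1$ returns to $Z_1$ infinitely often. At the return times $\gamma_n(x)\in\Gamma^{C_0}$, and $\gamma_n(x)o$ tends to $g(x)^+$. Thus $g(x)^+\in\Lambda(\Gamma^{C_0})$. The law of this point is not purely atomic, so $\Gamma^{C_0}$ is nonelementary. For the same reason, we can choose $x\in Z_1\cap\operatorname{supp}\mu$ so that $g(x)^+$ lies in $\Lambda(\Gamma^{C_0})$ but is not an endpoint of a complementary interval. Both components of $C_0\setminus\{g(x)^+,g(x)^-\}$ then meet $\Lambda(\Gamma^{C_0})$.

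Any bounded range of times $j$ has weight tending to zero in $\mu_k$. So, along a subsequence, there are $p_k\in Q_k$, $j_k\to\infty$ and $\beta_k\in\Gamma$ with
$$\beta_kg_{p_k}a^{j_k}\to g(x).$$
The circles $\beta_kC$ converge to $C_0$, and their points $\beta_kp_k,\beta_kq\in\Lambda$ converge to $g(x)^+,g(x)^-$. By Lemma~\ref{lm:isolation}(2), we have $\beta_kC=C_0$ for all large $k$.

The elements $\beta_k^{-1}$ therefore lie in one coset $\Gamma^C\beta$. So the points $g_{p_k}a^{j_k}o$ stay within bounded distance of an orbit of $\Gamma^C$. They accumulate on $J$, since $j_k\to\infty$. Hence $J$ meets $\Lambda(\Gamma^C)$, contrary to its choice.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
Suppose an invariant subset of $\cC^+$ has proper closure $\cX$, and let $C\in\cX\cap\cC^+$. By Theorem~\ref{thm:main}, the set $\Lambda(\Gamma^C)$ has positive dimension, so $\Gamma^C$ is nonelementary. By Lemma~\ref{lm:isolation}(1), the circle $C$ is isolated in $\cX$. It therefore belongs to the original subset, which is thus closed and discrete in $\cC^+$. A circle with nonelementary stabilizer passes through three fixed points of elements of $\Gamma$, so there are only countably many such circles.
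\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:generic}]
The squared trace of a nontrivial, non-peripheral element is a nonconstant holomorphic function on quasifuchsian space. So it is real only on a proper real analytic subset. Outside the union of these subsets, $\Gamma$ has no loxodromic element of real trace. It is then Zariski dense and no circle has a nonelementary stabilizer. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sequence}]
Suppose the closure $\cX$ of $\bigcup_k\Gamma C_k$ is proper. Take $Z=\mathrm{RF}M$, which is compact, and fix in advance a compact subset of $G$ whose interior covers $Z$, to contain the lift. Then $\gamma_1$ takes finitely many values, so Step 1 is automatic.

Choose $s>0$ with $2s<\inf_k\dim_H(C_k\cap\Lambda)$. Construct $\mu_k$ as above from a closed arc of $C_k$ and an $e^{-n_k}$-separated set of at least $e^{sn_k}$ limit points on it. The error in \eqref{eq:start} now depends on $C_k$ and the arc, and we take $n_k$ so large that it is $o(n_k)$. Step 2 applies unchanged. Step 3 gives a circle $C_0$ with $C_k\in\Gamma C_0$ for infinitely many $k$. This contradicts the assumption that the orbits are distinct.
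\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\Lambda_R$ be the set of endpoints of rays from $o$ that stay within distance $R$ of $\Gamma o$. Then $\Lambda_b=\bigcup_{R\in\mathbb N}\Lambda_R$. Run the proof of Theorem~\ref{thm:main} with $Q=J\cap\Lambda_R$. The closure of $\cY$ is now compact and forward invariant, and we take it as both $Z$ and the ambient space. Then $\gamma_1$ takes finitely many values, so Step 1 is automatic. Steps 2 and 3 do not use geometric finiteness. Hence, if $\overline{\Gamma C}$ is proper, every such $Q$ has upper box dimension zero.
\end{proof}

\end{document}
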